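\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\bG}{\mathbf G}
\newcommand{\ee}{\mathbf e}
\newcommand{\g}{\mathfrak g}
\newcommand{\OO}{\mathcal O}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calV}{\mathcal V}
\newcommand{\ang}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
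\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\MC}{MC}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Motivic curves on trialitarian Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Shimura varieties of type ${}^3D_4$, and hence not of abelian type, that contain a Hodge generic curve along which the canonical variation of Hodge structure comes from a family of smooth projective varieties. The curves arise from a rigid $\Spin_8$-local system on which Galois conjugation acts by triality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement}
Deligne \cite{Del79} proposed that Shimura varieties should be moduli spaces of motives. To give the problem a concrete form, take a Shimura datum $(\bG,X)$ with $\bG$ adjoint, a connected component $X^+$ of $X$, and a neat arithmetic group $\Gamma\subseteq \bG(\QQ)$ that preserves $X^+$. The Lie algebra of $\bG$ defines a rational variation of Hodge structure $\GG$ of weight $0$ on the variety $S_\Gamma:=\Gamma\backslash X^+$. We call a variation of weight $0$ \defi{motivic} if, over a dense Zariski open set, it is a direct summand of $R^{2n}f_*\QQ(n)$ for some $n$ and some smooth projective morphism $f$. The problem is to show that $\GG$ is motivic.

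For data of abelian type one can use abelian varieties. By the classification of Satake and Deligne, the remaining simple data have type $E_6$, type $E_7$ or mixed type $D$, and for these the problem is open; see \cite{Mil13} for a survey. The smallest examples have dimension $6$. They include the \defi{trialitarian} data, in which $\bG$ is a form of $\PSO_8$ over $\QQ$ whose three outer Dynkin nodes are permuted transitively by the Galois group. In this case $\bG_\RR\cong\PSO(6,2)$, so $X$ is a period domain of K3 type, but triality obstructs the Kuga--Satake construction.

We shall study the pointwise problem. Points on special subvarieties of abelian type, such as CM points, do carry motivic Hodge structures. The question is whether this holds at any \defi{Hodge generic} point, that is, any point whose Mumford--Tate group is $\bG$.

Liu and Zhu \cite{LZ17} proved that the Galois representations attached to points of arbitrary Shimura varieties are de Rham, as they must be if they come from geometry. Motives with exceptional groups were constructed by Dettweiler and Reiter \cite{DR10}, by Yun \cite{Yun14}, by Boxer et al.~\cite{BCE19}, and by Kr\"amer, Litt and Maculan \cite{KLM26}. None of these constructions gives a Hodge generic point of a trialitarian Shimura variety. We prove that such motivic points exist, and that they move in a curve.

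\begin{theorem}\label{T:main}
Let $F$ be the cyclic cubic field of conductor $7$ or $9$. There is a trialitarian Shimura datum $(\bG,X)$, with the Galois group acting on the Dynkin diagram of $\bG$ through $\Gal(F/\QQ)$, that has the following property. For each $\Gamma$ as above, there is a smooth connected complex curve $C$ and a morphism $C\to S_\Gamma$ such that $\pi_1(C)$ has Zariski dense image in $\bG$ and the pullback of $\GG$ to $C$ is motivic.
\end{theorem}

\begin{corollary}\label{C:main}
With $(\bG,X)$ as in Theorem~\ref{T:main}, there is a dense set of Hodge generic points $h\in X^+$ for which the Hodge structure $(\operatorname{Lie}\bG,h)$ occurs, up to a Tate twist, in the cohomology of a smooth projective variety. None of these Hodge structures lies in the Tannakian category generated by the cohomology of abelian varieties.
\end{corollary}

\begin{remark}
We do not prove that $\GG$ is motivic on all of $S_\Gamma$. That remains open, even for the two data of Theorem~\ref{T:main}.
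\end{remark}

\subsection{The local systems}\label{SS:intro local}
Set $\ee(r):=\exp(2\pi i r)$. According as $F$ has conductor $7$ or $9$, define
\[
m:=14,\quad (b_1,b_2,b_3):=\tfrac1{14}(1,3,5)\qquad\text{or}\qquad m:=18,\quad (b_1,b_2,b_3):=\tfrac1{18}(1,5,7).
\]
Put $\beta_i:=\ee(b_i)$. The six numbers $\beta_i^{\pm1}$ are the primitive $m$-th roots of unity, and $F=\QQ(\beta_i+\beta_i^{-1})$. The indices $i,j,k$ will be distinct elements of $\{1,2,3\}$ whenever all three occur together.

Let $G:=\Spin_8(\CC)$, with Lie algebra $\g$, and let $R_1,R_2,R_3$ be its irreducible representations of dimension $8$. There are semisimple elements $y$ and $z$ of $G$, written down in \S\ref{SS:spin}, whose eigenvalues on $R_i$ are
\begin{equation}\label{E:eigenvalues}
y:\ \ \beta_i,\ \beta_i,\ \beta_i^{-1},\ \beta_i^{-1},\ \beta_j^{\pm1}\beta_k^{\pm1};\qquad\qquad
z:\ \ 1,\ 1,\ \ee(\pm\tfrac17),\ \ee(\pm\tfrac27),\ \ee(\pm\tfrac37).
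\end{equation}
A \defi{root element} of $G$ is a conjugate of a non-trivial element of a root subgroup.

Let $U:=\PP^1_\CC-\{0,1,\infty\}$, with coordinate $w$. Choose loops $\gamma_0,\gamma_1,\gamma_\infty$ around the punctures that generate $\pi_1(U)$ and satisfy $\gamma_1\gamma_0\gamma_\infty=1$. A homomorphism $\rho\colon\pi_1(U)\to G$ is \defi{admissible} if $\rho(\gamma_1)$ is a root element, $\rho(\gamma_0)$ is conjugate to $y$, and $\rho(\gamma_\infty)$ is conjugate to $z$. For a complex local system $V$ and $\sigma\in\Aut(\CC)$, let $V^\sigma$ be the local system obtained by applying $\sigma$ to the monodromy matrices.

\begin{theorem}\label{T:local}
There is an admissible homomorphism $\rho$ such that the local systems $V_i:=R_i\circ\rho$ have the following properties.
\begin{enumerate}[\upshape(i)]
\item $V_2$ underlies a polarized real variation of Hodge structure with Hodge numbers $(1,6,1)$.
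\item If $\sigma\in\Aut(\CC)$ and $\sigma(\beta_i)=\beta_{i'}^{\pm1}$, then $V_i^\sigma\cong V_{i'}$.
\item The image of $\rho$ is Zariski dense in $G$, and the traces of each $V_i$ are algebraic integers.
\end{enumerate}
\end{theorem}

\subsection{The surfaces}
Theorem~\ref{T:local} yields the Shimura datum and the curve. The link with geometry is the following.

\begin{theorem}\label{T:surfaces}
There is a dense open $U'\subseteq U$ and a smooth projective family of surfaces $f\colon Y\to U'$ such that $V_2|_{U'}$ is a direct summand of $R^2f_*\CC$.
\end{theorem}

F{\ae}rgeman \cite{Fae24} has shown, using the geometric Langlands program, that irreducible rigid local systems on curves with semisimple structure group and quasi-unipotent local monodromy have geometric origin. We will not use this. Our proof of Theorem~\ref{T:surfaces} builds $Y$ from an abelian scheme over $U$.

\section{Basic properties and an overview}\label{S:basics}

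The two lemmas of this section are linear algebra. Their proofs are in Appendix~\ref{S:appendix}.

\subsection{The group $\Spin_8$}\label{SS:spin}
Fix a maximal torus of $G$ with the usual coordinates $\varepsilon_0,\varepsilon_1,\varepsilon_2,\varepsilon_3$ on its Lie algebra. We number the representations so that $R_2$ has weights $\pm\varepsilon_r$, while $R_1$ and $R_3$ have the weights $\frac12(\pm\varepsilon_0\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3)$ with an even and an odd number of minus signs, respectively. Each $R_i$ is orthogonal and satisfies $\bigwedge^2R_i\cong\g$. We let $\Aut(\CC)$ act on $G$ through the split form over $\QQ$.

Define $(a_1,a_2,a_3):=(b_2,\,b_3-b_1,\,b_3+b_1)$ and $t_r:=r/7$ for $1\le r\le3$. So
\[
126\,(a_1,a_2,a_3)=(27,36,54)\ \text{ or }\ (35,42,56),\qquad 126\,(t_1,t_2,t_3)=(18,36,54).
\]
In both cases we have $t_1+t_2=t_3$ and
\begin{equation}\label{E:inequalities}
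a_1<a_2<a_3<\tfrac12,\qquad t_1<a_1<t_2<a_3,\qquad a_2<t_3,\qquad {\sum}_r|a_r-t_r|<a_1.
\end{equation}
We set
\[
\xi_0:=(a_1,a_1,a_2,a_3),\qquad \xi_\infty:=(0,-t_1,-t_2,-t_3),\qquad y:=\exp(2\pi i\xi_0),\qquad z:=\exp(2\pi i\xi_\infty).
\]

\begin{lemma}\label{L:classes}
\hfill
\begin{enumerate}[\upshape(i)]
\item The eigenvalues of $y$ and $z$ on the $R_i$ are given by \eqref{E:eigenvalues}. A semisimple conjugacy class of $G$ is determined by its eigenvalues on $R_1$, $R_2$ and $R_3$.
\item The conjugacy classes of a root element, of $y$ and of $z$ have dimensions $10$, $22$ and $24$.
\item Take $\sigma\in\Aut(\CC)$, and define $i\mapsto i'$ by $\sigma(\beta_i)=\beta_{i'}^{\pm1}$. There is an algebraic automorphism $\tau$ of $G$ with $R_{i'}\circ\tau\cong R_i$ for all $i$. If $\rho$ is admissible, then so is $\tau\circ\sigma\circ\rho$.
\end{enumerate}
\end{lemma}

\subsection{Rigidity}
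The next lemma is an analogue of Levelt's theorem for hypergeometric groups, cf.~\cite[Theorem~3.5]{BH89}.

\begin{lemma}\label{L:rigid}
If $\rho$ and $\rho'$ are admissible, then $R_2\circ\rho$ and $R_2\circ\rho'$ have the same character.
\end{lemma}

\subsection{Brief overview}
In \S\ref{S:Higgs}, we write down a stable parabolic Higgs bundle of type $(1,6,1)$. Simpson's correspondence turns it into an admissible $\rho$.

The two lemmas above then force Galois conjugation to permute $V_1$, $V_2$ and $V_3$. So although each $V_i$ has trace field $F$, their common exterior square has rational traces. This is the source of the trialitarian group over $\QQ$. The details are in \S\ref{S:monodromy}.

The local systems $V_1$ and $V_3$ have Hodge numbers $(4,4)$, but their conjugate $V_2$ has three Hodge types, so they do not come from an abelian scheme. In \S\ref{S:convolution}, we find a middle convolution of $V_2$ all of whose conjugates have at most two Hodge types. This local system does come from an abelian scheme, and inverting the convolution gives the surfaces. Lam and Litt \cite{LL23} use middle convolution in a similar way to prove that certain local systems of rank $2$ have geometric origin.

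\section{A Higgs bundle}\label{S:Higgs}

\subsection{Parabolic bundles}\label{SS:parabolic}
We follow \cite{Sim90}, where parabolic bundles are called filtered bundles. Let $D=\sum c_P[P]$ be a real divisor supported on the punctures. We denote by $\OO(D)$ the trivial line bundle on the punctured line, with the parabolic structure in which the generator has size $|w_P|^{c_P}$ near $P$. Here $w_P$ is a local parameter. The degree of $\OO(D)$ is $\sum c_P$. Subbundles are always saturated and carry the induced parabolic structure.

Degree is additive in exact sequences. A generically bijective morphism of parabolic bundles does not decrease the degree, and it is an isomorphism if the degrees agree. Consequently:
\begin{itemize}
\item[$(*)$] If a parabolic bundle is an iterated extension of line bundles of degrees $d_1,\dots,d_n$, then each non-zero subbundle has degree at most $\sum_{r\in I}d_r$ for some non-empty set $I$.
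\end{itemize}
In a bundle $\bigoplus_r\OO(c_r[0]+c_r'[\infty])$, a vector whose non-zero entries are monomials $\pm w^{n_r}$ spans a line subbundle of degree
\begin{equation}\label{E:degree}
\min(c_r+n_r)+\min(c_r'-n_r),
\end{equation}
where the minima are over the non-zero entries.

We will use the following case of the main theorem of \cite{Sim90}; see also Theorems~7 and~8 there.

\begin{theorem}[Simpson]\label{T:Simpson}
Let $(\calV,\theta)$ be a stable parabolic system of Hodge bundles of degree $0$ on a punctured curve. It has a harmonic metric adapted to the parabolic structure, unique up to a scalar, and this metric defines an irreducible polarized complex variation of Hodge structure.

For any variation that arises from a parabolic system of Hodge bundles with an adapted harmonic metric, the local monodromy at $P$ has eigenvalues $\ee(-c)$, where $c$ runs over the parabolic weights at $P$. Its unipotent part has the same Jordan type as the graded residue of $\theta$ at $P$.
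\end{theorem}

Stability may be tested on graded subbundles. Indeed, passing to the associated graded of a $\theta$-stable subbundle preserves the rank and does not decrease the degree.

\subsection{Construction}\label{SS:construction}
For $i\in\{1,2,3\}$, give the trivial bundle $R_i\otimes\OO_U$ the parabolic structure
\[
\calV_i:={\bigoplus}_{\varpi}\,\OO\big(\varpi(\xi_0)[0]+\varpi(\xi_\infty)[\infty]\big),
\]
where $\varpi$ runs over the weights of $R_i$. It has degree $0$. We grade $\calV_i$ by the values $\varpi(\mu)$, where $\mu:=(1,0,0,0)$.

Choose a basis $\ell,\ell',e_1,e_2,e_3,f_1,f_2,f_3$ of $R_2$, where $\ell,\ell',e_r,f_r$ have weights $\varepsilon_0,-\varepsilon_0,\varepsilon_r,-\varepsilon_r$. We normalize it so that the invariant symmetric form satisfies $\ang{\ell}{\ell'}=\ang{e_r}{f_r}=1$. The grading is then $\calV_2=\calL\oplus\calE\oplus\calL^{-1}$, where
\[
\calL=\OO(a_1[0])\,\ell,\qquad 
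\calE=\bigoplus_{r=1}^3\Big(\OO(a_r[0]-t_r[\infty])\,e_r\oplus\OO(-a_r[0]+t_r[\infty])\,f_r\Big).
\]
The vector
\[
\eta:=e_2+e_3+w\,(f_1+f_2-f_3)
\]
is non-zero and isotropic for every $w\in\CC$. With $\omega:=dw/(w(w-1))$, define a $\g$-valued $1$-form $\theta$ by
\[
\theta(\ell)=\eta\,\omega,\qquad \theta(e)=-\ang{e}{\eta}\,\ell'\omega\quad(e\in\calE),\qquad\theta(\ell')=0.
\]
It acts on each $\calV_i$ and lowers the grading by one.

Measured against logarithmic forms, the entries of $\theta$ vanish at $0$ to the orders $a_2-a_1$, $a_3-a_1$ and $1-a_r-a_1$. They vanish at $\infty$ to the orders $1-t_2$, $1-t_3$ and $t_r$. All these numbers are positive. So $\theta$ is a parabolic Higgs field whose graded residues at $0$ and $\infty$ are zero. Its residue at $1$ has rank $2$ and square zero on $R_2$.

\begin{proposition}\label{P:stable}
The parabolic Higgs bundle $(\calV_2,\theta)$ is stable.
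\end{proposition}
\begin{proof}
Let $\calN\subseteq\calE$ be the line subbundle spanned by $\eta$. By \eqref{E:degree} it has degree $a_2+t_1-1$. Every subbundle $\calF$ of $\calE$ satisfies $\deg\calF^\perp=\deg\calF$, since $\calE/\calF^\perp\cong\calF^\vee$.

The following five independent vectors lie in $\calN^\perp$. They span line subbundles $\calN_1,\dots,\calN_5$ of the degrees shown.
\[
\begin{array}{c|ccccc}
 &\calN_1&\calN_2&\calN_3&\calN_4&\calN_5\\ \hline
\text{vector}& e_1-e_2 & e_2+e_3 & e_3+wf_3 & f_3-f_2 & f_1\\
\text{degree}& a_1-t_2 & a_2-t_3 & a_3+t_3-1 & t_2-a_3 & t_1-a_1
\end{array}
\]
The degrees add up to $a_2+t_1-1=\deg\calN^\perp$, so $\calN^\perp=\calN_1\oplus\dots\oplus\calN_5$. They are all negative by \eqref{E:inequalities}. By $(*)$, every non-zero subbundle of $\calN^\perp$ has negative degree.

Now take a non-zero proper graded $\theta$-stable subbundle of $\calV_2$, and let $\calF$ be its part in $\calE$. There are four cases.

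\emph{The subbundle is $\calF$.} Then $0\ne\calF\subseteq\calN^\perp$, so its degree is negative.

\emph{The subbundle is $\calL\oplus\calF\oplus\calL^{-1}$.} Then $\calN\subseteq\calF\neq\calE$, and hence $0\ne\calF^\perp\subseteq\calN^\perp$. The degree is $\deg\calF=\deg\calF^\perp<0$.

\emph{The subbundle is $\calF\oplus\calL^{-1}$.} The summands of $\calE$ have degrees $\pm(a_r-t_r)$. By $(*)$ and \eqref{E:inequalities}, the degree is at most $\sum_r|a_r-t_r|-a_1<0$.

\emph{The subbundle is $\calL\oplus\calF$.} Then $\calN\subseteq\calF\subseteq\calN^\perp$. The subbundle $\calM:=\calN_2\oplus\calN_4\oplus\calN_5$ is maximal isotropic in $\calE$ and contains $\calN$. The quotient $\calN^\perp/\calM\cong\calN_1\oplus\calN_3$ is a sum of two negative line bundles, so its dual $\calM/\calN$ is a sum of two positive ones. Applying $(*)$ to $\calN^\perp/\calN$ gives $\deg\calF\le\deg\calM$. Since $t_1+t_2=t_3$, we have $\deg\calM=a_2-a_3-a_1$. Therefore $\deg(\calL\oplus\calF)\le a_2-a_3<0$.
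\end{proof}

\subsection{The representation $\rho$}

\begin{proposition}\label{P:existence}
There is an admissible $\rho$ such that each $V_i:=R_i\circ\rho$ underlies a polarized complex variation of Hodge structure with Higgs bundle $(\calV_i,\theta)$. The local system $V_2$ is irreducible, and its variation is real with Hodge numbers $(1,6,1)$.
\end{proposition}
\begin{proof}
By Theorem~\ref{T:Simpson} and Proposition~\ref{P:stable}, $(\calV_2,\theta)$ has an adapted harmonic metric. The dual metric, transported by $\ang{\,}{\,}$, is also adapted and harmonic. After scaling, the two therefore agree. The metric is thus a map from $U$ to the symmetric space of $\SO_8(\CC)$, which is also the symmetric space of $G$.

This map induces a metric on each $\calV_i$. Hitchin's equation is an identity in $\g$, so these metrics are harmonic. They are also adapted. Indeed, being adapted means that the distance in the symmetric space to the diagonal model metric is $o(\log|w_P|^{-1})$, and every representation preserves this condition. We obtain a flat $G$-connection, and we let $\rho$ be its monodromy.

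By Theorem~\ref{T:Simpson}, $\rho(\gamma_0)$ and $\rho(\gamma_\infty)$ are semisimple and have the same eigenvalues on each $R_i$ as $y$ and $z$. They are conjugate to $y$ and $z$ by Lemma~\ref{L:classes}(i). The element $\rho(\gamma_1)$ is unipotent on each $R_i$ and has Jordan type $(2,2,1,1,1,1)$ on $R_2$, so it is a root element.

Finally, the metric and the grading reduce $\calV_2$ to the group $\SO(2)\times\SO(6)$. The flat connection preserves the corresponding real form of signature $(2,6)$, so the variation on $V_2$ is real.
\end{proof}

We fix this $\rho$ for the rest of the paper.

\section{The monodromy group}\label{S:monodromy}

\subsection{Galois conjugates}

\begin{lemma}\label{L:conjugates}
If $\sigma\in\Aut(\CC)$ and $\sigma(\beta_i)=\beta_{i'}^{\pm1}$, then $V_i^\sigma\cong V_{i'}$. The local systems $V_1,V_2,V_3$ are irreducible and pairwise non-isomorphic. The representation $\Ad\circ\rho$ has rational traces.
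\end{lemma}
\begin{proof}
Take $\tau$ as in Lemma~\ref{L:classes}(iii), and put $\rho':=\tau\circ\sigma\circ\rho$. Then $V_i^\sigma\cong R_{i'}\circ\rho'$. If $i'=2$, then $V_i^\sigma\cong V_2$ by Lemma~\ref{L:rigid} and the irreducibility of $V_2$. The group $\Aut(\CC)$ permutes the three pairs $\{\beta_i^{\pm1}\}$ transitively, so the general case follows by composing automorphisms. In particular, each $V_i$ is a conjugate of $V_2$ and is irreducible.

The only repeated eigenvalues of $\gamma_0$ on $V_2$ are $\beta_2^{\pm1}$, since $0<a_1<a_2<a_3<\frac12$. By conjugation, the only repeated eigenvalues on $V_i$ are $\beta_i^{\pm1}$. So the $V_i$ are pairwise non-isomorphic. The last assertion holds because $\Ad\circ\rho\cong\bigwedge^2V_i$ for every $i$.
\end{proof}

\subsection{Density}

\begin{lemma}\label{L:dense}
The image of $\rho$ is Zariski dense in $G$.
\end{lemma}
\begin{proof}
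Let $H$ be the Zariski closure of the image. The unipotent element $\rho(\gamma_1)$ lies in $H^\circ$. So $H/H^\circ$ is generated by $\rho(\gamma_\infty)$ and has order $1$ or $7$. Each $R_i$ is irreducible of dimension $8$ under $H$, so by Clifford theory it remains irreducible under $H^\circ$. The Lie algebra $\mathfrak h$ of $H$ is therefore semisimple, and each $R_i$ is a faithful irreducible orthogonal representation of $\mathfrak h$.

Suppose that $\mathfrak h\neq\g$. The faithful irreducible orthogonal representations of dimension $8$ of semisimple Lie algebras other than $D_4$ are the following:
\begin{itemize}
\item the adjoint representation of $A_2$,
\item the spin representation of $B_3$,
\item the representation $2\otimes4$ of $A_1\times C_2$,
\item the representations $2\otimes4$ and $4\otimes2$ of $A_1\times A_1$.
\end{itemize}
No algebra in this list has three of them. So there are $i\neq j$ such that $R_i$ and $R_j$ are isomorphic as representations of $H^\circ$. Hence $V_i\cong V_j\otimes\chi$ for a character $\chi$ of $H/H^\circ$. The only repeated eigenvalue of $\gamma_\infty$ on $V_i$ and on $V_j$ is $1$, so $\chi$ is trivial. This contradicts Lemma~\ref{L:conjugates}.
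\end{proof}

\subsection{Integrality}
From now on, $\iota$ denotes the inclusion of a punctured line in $\PP^1$. The following is a special case of the main theorem of \cite{KP22}, which extends work of Esnault and Groechenig \cite{EG18}.

\begin{theorem}[Klevdal--Patrikis]\label{T:KP}
Let $H$ be a connected semisimple complex group with Lie algebra $\mathfrak h$. Let $r\colon\pi_1(U)\to H$ be a homomorphism with Zariski dense image and quasi-unipotent local monodromy. If $H^1(\PP^1,\iota_*\mathfrak h)=0$, then $r$ is conjugate to a homomorphism defined over the ring of integers of a number field.
\end{theorem}

\begin{lemma}\label{L:integral}
The traces of each $V_i$ are algebraic integers, and those of $\Ad\circ\rho$ lie in $\ZZ$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:classes}(ii), the sheaf $\iota_*\g$ has Euler characteristic $2\cdot28-(10+22+24)=0$. Its $H^0$ and $H^2$ vanish by Lemma~\ref{L:dense}, so its $H^1$ vanishes too. Now apply Theorem~\ref{T:KP} and Lemma~\ref{L:conjugates}.
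\end{proof}

\section{Middle convolution}\label{S:convolution}

\subsection{The local system $W$}
Let $K:=\QQ(\ee(1/126))$. The traces of $V_2$ lie in $F\subseteq K$ by Lemma~\ref{L:conjugates}. The $K$-span of its monodromy group is thus a central simple algebra of degree $8$. This algebra is split, because $\gamma_\infty$ has the simple eigenvalue $\ee(1/7)\in K$. So $V_2$ is defined over $K$. It has a stable $\OO_K$-lattice since it is absolutely irreducible with integral traces.

Take $b\in\QQ-\ZZ$ and a local system $V$ on $U$. Katz's \defi{middle convolution} $\MC_b(V)$ is the local system on $U$ whose fiber at $s$ is
\[
H^1\big(\PP^1,\ \iota_*(V\otimes(w-s)^{b})\big).
\]
Here we write a multivalued function for the rank one local system that it spans. If $V$ is irreducible of rank at least $2$, then $\MC_b(V)$ is irreducible and $\MC_{-b}(\MC_b(V))\cong V$; see \cite[\S\S2.8--2.9]{Kat96}. If $V$ underlies a polarized complex variation of Hodge structure with quasi-unipotent local monodromy, then so does $\MC_b(V)$. Its fibers carry the Hodge structures of Zucker \cite{Zuc79}; see \cite{DS13}.

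Define
\[
W:=\MC_{-b_2}(V_2\otimes w^{b_2}).
\]
It is an absolutely irreducible local system over $K$ with a stable $\OO_K$-lattice. By Lemma~\ref{L:conjugates}, each Galois conjugate of $W$ has fibers
\begin{equation}\label{E:fibers}
H^1\Big(\PP^1,\ \iota_*\big(V_i\otimes\big(\tfrac{w}{w-s}\big)^{\pm b_i}\big)\Big)
\end{equation}
for some $i$ and some choice of sign.

\subsection{Hodge numbers}

\begin{proposition}\label{P:level}
Each of the Hodge structures \eqref{E:fibers} is concentrated in two adjacent Hodge types.
\end{proposition}
\begin{proof}
The two rank one twists in \eqref{E:fibers} are unitary. They correspond to the parabolic line bundles $\OO(\pm D_i)$, where $D_i:=b_i[0]-b_i[s]$.

If a variation has $n$ consecutive Hodge types, then its $H^1$ is concentrated in $n+1$ consecutive types. By \cite{Zuc79}, the top one of these is the space of square integrable holomorphic $1$-forms with values in the top Hodge bundle. Since $V_i$ is self-dual, the bottom piece for one twist is dual to the top piece for the other. We have $n=3$ for $V_2$, and $n=2$ for $V_1$ and $V_3$. So it suffices to show that the top piece vanishes for
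\begin{equation}\label{E:four}
\calV_2(D_2),\qquad \calV_2(-D_2),\qquad \calV_1(D_1),\qquad \calV_3(D_3).
\end{equation}

In each case the top Hodge bundle is a direct sum of bundles $\OO(D)$. All local monodromies have Jordan blocks of size at most $2$. By the norm estimates \cite[\S7]{Sim90}, the Hodge norm near a puncture $P$ is therefore bounded below by a constant times $\big|\log|w_P|\big|^{-1/2}$ times the model norm. If $D=\sum c_P[P]$, then the component in $\OO(D)$ of a square integrable form has order greater than $-1-c_P$ at $P$. This component is thus a global section of $\Omega^1_{\PP^1}(\sum\lceil c_P\rceil[P])$, and it vanishes when
\begin{equation}\label{E:ceiling}
{\sum}_P\lceil c_P\rceil\le1.
\end{equation}

For the first two bundles in \eqref{E:four}, the top Hodge bundles are $\OO(2b_2[0]-b_2[s])$ and $\OO(b_2[s])$. Both satisfy \eqref{E:ceiling}.

For the last two, the summands correspond to the weights $\frac12(\varepsilon_0\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3)$. We have $\lceil c_1\rceil=\lceil c_s\rceil=0$, and the other coefficients are as follows.
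\[
\begin{array}{c|c|c}
\multicolumn{3}{c}{\calV_1(D_1)}\\
\text{signs}&c_0&c_\infty\\ \hline
{+}{+}{+}& b_1+b_2+b_3&-3/7\\
{+}{-}{-}& b_1+b_2-b_3&2/7\\
{-}{+}{-}& 0&1/7\\
{-}{-}{+}& 2b_1&0
\end{array}
\qquad\qquad
\begin{array}{c|c|c}
\multicolumn{3}{c}{\calV_3(D_3)}\\
\text{signs}&c_0&c_\infty\\ \hline
{+}{-}{+}& b_1+b_2+b_3&-1/7\\
{+}{+}{-}& -b_1+b_2+b_3&0\\
{-}{+}{+}& 2b_3&-2/7\\
{-}{-}{-}& 0&3/7
\end{array}
\]
We have $b_1+b_2<b_3<\frac12$. So $c_0<1$ in every row, and $c_0\le0$ in every row with $c_\infty>0$. This proves \eqref{E:ceiling}.
\end{proof}

\subsection{An abelian scheme}
The argument for the next proposition is due to Simpson, cf.~\cite[Theorem~5]{Sim92} and \cite{CS08}.

\begin{proposition}\label{P:abelian}
There is an abelian scheme $\pi\colon A\to U$ such that $W\otimes_K\CC$ is a direct summand of $R^1\pi_*\CC$.
\end{proposition}
\begin{proof}
View $W$ as a local system of $\QQ$-vector spaces. It has a stable lattice, and $W\otimes_\QQ\CC=\bigoplus_\sigma W^\sigma$, where $\sigma$ runs over the embeddings of $K$ in $\CC$. Choose one $\sigma$ from each complex conjugate pair. By Proposition~\ref{P:level}, we can label the Hodge types of $W^\sigma$ as $(1,0)$ and $(0,1)$. Give $W^{\bar\sigma}$ the complex conjugate Hodge structure. This makes $W$ a rational variation of type $\{(1,0),(0,1)\}$.

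Each $W^\sigma$ is irreducible and has a flat polarizing hermitian form. So $W$ has a non-degenerate flat hermitian form $\psi$ over $K$, and each $\sigma(\psi)$ is a real multiple of the polarizing form. For a totally imaginary $\lambda\in K$ with suitable signs at the archimedean places, the alternating form $\operatorname{Tr}_{K/\QQ}(\lambda\psi)$ is a polarization of $W$. A polarizable integral variation of type $\{(1,0),(0,1)\}$ on $U$ comes from an abelian scheme \cite[4.4.3]{Del71}.
\end{proof}

\section{Proof of Theorems~\ref{T:main}, \ref{T:local} and \ref{T:surfaces}}\label{S:proofs}

\subsection{Proof of Theorem~\ref{T:local}}
Part (i) is Proposition~\ref{P:existence}, and part (ii) is Lemma~\ref{L:conjugates}. Part (iii) follows from Lemmas~\ref{L:dense} and~\ref{L:integral}.

\subsection{Proof of Theorem~\ref{T:surfaces}}
Inverting the convolution gives $V_2\otimes w^{b_2}\cong\MC_{b_2}(W)$. So $V_2$ is the local system with fibers
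\[
H^1\Big(\PP^1,\ \iota_*\big(W\otimes\big(\tfrac{w-s}{s}\big)^{b_2}\big)\Big).
\]
For $s\in U$, let $B_s$ be the cyclic cover $v^m=(w-s)/s$ of $U-\{s\}$. Let $Z_s\to B_s$ be the pullback of the abelian scheme $A$ of Proposition~\ref{P:abelian}. The varieties $Z_s$ form a smooth family over $U$.

The displayed space is a direct summand of the parabolic part of $H^1(B_s,R^1\pi_*\CC)$, and this part is pure of weight $2$. Since $B_s$ is an affine curve, the Leray spectral sequence identifies $H^1(B_s,R^1\pi_*\CC)$ with a subspace of $H^2(Z_s,\CC)$. So the displayed space lies in the weight $2$ part of $H^2(Z_s,\CC)$, which is the image of the $H^2$ of any smooth compactification \cite[3.2.17]{Del71}.

Choose a smooth projective compactification of the generic fiber, and spread it out to a smooth projective morphism $f$ over a dense open $U'\subseteq U$. The identifications above hold in the family, so $V_2|_{U'}$ is a subquotient of $R^2f_*\CC$. It is a direct summand by semisimplicity. By the Lefschetz hyperplane theorem we may take the fibers of $f$ to be surfaces, after shrinking $U'$.

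\subsection{The Shimura datum}
Let $\Delta$ be the image of $\Ad\circ\rho$ in the adjoint group $G^{\rm ad}$. We attach a group over $\QQ$ to $\Delta$ by the method of Vinberg \cite{Vin71}.

Let $\Lambda$ be the $\ZZ$-span of $\Delta$ in $\End(\g)$. By Lemma~\ref{L:dense} and Burnside's theorem, $\Delta$ contains a basis of $\End(\g)$. By Lemma~\ref{L:integral}, $\Lambda$ lies in the $\ZZ$-span of the dual basis for the trace form. So $\Lambda$ is a lattice with $\Lambda\otimes\CC=\End(\g)$. Let $\bG$ be the Zariski closure of $\Delta$ in $\GL(\Lambda\otimes\QQ)$, where $\Delta$ acts by left multiplication. Then $\bG_\CC=G^{\rm ad}$, and $\Delta$ lies in an arithmetic subgroup of $\bG(\QQ)$.

\begin{lemma}\label{L:form}
The Galois group of $\QQ$ permutes the outer nodes of the Dynkin diagram of $\bG$ cyclically, through $\Gal(F/\QQ)$. We have $\bG_\RR\cong\PSO(6,2)$.
\end{lemma}
\begin{proof}
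The outer nodes correspond to the $R_i$. The functions $\phi_i:=(\tr R_i)^2$ are three distinct regular functions on $\bG_\CC$. If $\sigma(\beta_i)=\beta_{i'}^{\pm1}$, then $\sigma(\phi_i(\delta))=\phi_{i'}(\delta)$ for all $\delta\in\Delta$ by Lemma~\ref{L:conjugates}. Since $\Delta$ is a Zariski dense set of rational points, $\sigma$ takes $\phi_i$ to $\phi_{i'}$. This proves the first assertion.

By Proposition~\ref{P:existence}, $\Delta$ lies in the real form $\PSO(6,2)$ of $G^{\rm ad}$ attached to the real structure on $V_2$. A Zariski dense subgroup lies in at most one real form, so this form is $\bG_\RR$.
\end{proof}

Normalize the real variation on $V_2$ to have weight $0$. Each point of the universal cover $\widetilde U$ then gives a homomorphism $h\colon\operatorname{Res}_{\CC/\RR}\mathbf G_m\to\bG_\RR$ whose Hodge cocharacter is conjugate to $\mu$. It gives $\g$ the Hodge types $(-1,1)$, $(0,0)$ and $(1,-1)$. Conjugation by $h(i)$ is a Cartan involution since the variation is polarized. The conjugacy class $X$ of $h$ therefore defines a Shimura datum $(\bG,X)$, which is trialitarian by Lemma~\ref{L:form}. We also obtain a holomorphic period map from $\widetilde U$ to a component $X^+$ of $X$, equivariant for $\pi_1(U)\to\Delta$. The choice of component is immaterial, since $\bG(\QQ)$ is dense in $\bG(\RR)$.

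\subsection{Proof of Theorem~\ref{T:main}}
The group $\Gamma\cap\Delta$ has finite index in $\Delta$. Let $C\to U$ be the corresponding connected finite \'etale cover. The period map descends to a map $C\to S_\Gamma$, which is algebraic by Borel's theorem \cite{Bor72}. The image $\Gamma\cap\Delta$ of $\pi_1(C)$ is Zariski dense in $\bG$.

The pullback of $\GG$ to $C$ descends to the rational variation $\GG_U$ on $U$ given by the action of $\Delta$ on $\operatorname{Lie}\bG$. It remains to show that $\GG_U$ is motivic.

Take $f\colon Y\to U'$ as in Theorem~\ref{T:surfaces}, put $\HH:=R^2f_*\QQ$, and work over $U'$. The local system $\GG_U\otimes\CC\cong\bigwedge^2V_2$ is a summand of $\HH^{\otimes2}\otimes\CC$. So the space $M$ of maps of local systems $\GG_U\to\HH^{\otimes2}$ is non-zero. By the theorem of the fixed part, $M$ is a rational Hodge structure and the evaluation map $\GG_U\otimes M\to\HH^{\otimes2}$ is a morphism of variations. This map is injective because $\GG_U$ is absolutely irreducible.

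The Lie bracket embeds $\GG_U$ in $\End(\GG_U)$, and hence in $\End(\GG_U\otimes M)$. Polarizable variations form a semisimple category, so $\GG_U$ is a direct summand of $\End(\HH^{\otimes2})\cong\HH^{\otimes4}(4)$. By the K\"unneth formula it is a direct summand of $R^8f'_*\QQ(4)$, where $f'$ is the fourth fiber power of $f$.

\subsection{Proof of Corollary~\ref{C:main}}
For all but countably many points of $C$, the Mumford--Tate group contains a finite index subgroup of the monodromy group \cite[Proposition~7.5]{Del72}, and so equals $\bG$. Theorem~\ref{T:main} thus gives a Hodge generic $h\in X^+$ whose Hodge structure is motivic. Its translates under $\bG(\QQ)$ have isomorphic Hodge structures, and they are dense in $X$ by real approximation.

The last assertion is Deligne's obstruction \cite[\S1.3 and \S2.3]{Del79}, which we recall. Suppose that $(\operatorname{Lie}\bG,h)$ lies in the Tannakian category generated by $H^1(B,\QQ)$ for an abelian variety $B$. Then $\operatorname{Lie}\bG$ is a direct factor of the Lie algebra of the Mumford--Tate group of $B$, compatibly with the Hodge cocharacters. Since $H^1(B,\CC)$ has only two Hodge types, the weights of $\mu$ on each irreducible $\g$-summand lie in an interval of length $1$. The only non-trivial irreducible representations with this property are $R_1$ and $R_3$. However, the set of non-trivial summands is non-empty and Galois stable, so it contains $R_2$ by Lemma~\ref{L:form}. This is a contradiction.

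\appendix
\section{Proofs of the lemmas in \S\ref{S:basics}}\label{S:appendix}

Consider the four mutually orthogonal roots
\[
\alpha_0:=\varepsilon_0-\varepsilon_1,\qquad\alpha_1:=\varepsilon_3-\varepsilon_2,\qquad\alpha_2:=\varepsilon_0+\varepsilon_1,\qquad\alpha_3:=\varepsilon_3+\varepsilon_2.
\]
The roots of $G$ are $\pm\alpha_r$ and $\frac12(\pm\alpha_0\pm\alpha_1\pm\alpha_2\pm\alpha_3)$. The weights of $R_i$ are
\begin{equation}\label{E:weights}
\tfrac12(\pm\alpha_0\pm\alpha_i)\quad\text{and}\quad\tfrac12(\pm\alpha_j\pm\alpha_k).
\end{equation}

\subsection{Proof of Lemma~\ref{L:classes}}
The values of $(\alpha_0,\alpha_1,\alpha_2,\alpha_3)$ on $\xi_0$ and $\xi_\infty$ are $(0,2b_1,2b_2,2b_3)$ and $\frac17(1,-1,-1,-5)$. With \eqref{E:weights}, this gives \eqref{E:eigenvalues}. Since $G$ is simply connected, its semisimple classes are separated by the characters of the fundamental representations $R_1$, $R_2$, $R_3$ and $\bigwedge^2R_2$. This proves (i).

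The minimal unipotent class of $D_4$ has dimension $10$. None of the numbers $2b_i$ and $b_1\pm b_2\pm b_3$ is an integer, so $\pm\alpha_0$ are the only roots that are trivial on $y$. The centralizer of $y$ thus has dimension $6$. No root is trivial on $z$, so its centralizer has dimension $4$. This proves (ii).

The permutation $i\mapsto i'$ has order $1$ or $3$, since it comes from the group $(\ZZ/m\ZZ)^\times/\{\pm1\}$. Fixing $\alpha_0$ and permuting $\alpha_1,\alpha_2,\alpha_3$ gives an automorphism of the root system, which lifts to $G$. By \eqref{E:weights}, this provides $\tau$. The eigenvalues of $\tau(\sigma(y))$ on $R_{i'}$ are the images under $\sigma$ of the eigenvalues of $y$ on $R_i$. By \eqref{E:eigenvalues}, these are the eigenvalues of $y$ on $R_{i'}$. So $\tau(\sigma(y))$ is conjugate to $y$ by (i). The same argument applies to $z$. Both $\sigma$ and $\tau$ preserve the class of root elements, which completes the proof of (iii).

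\subsection{Proof of Lemma~\ref{L:rigid}}
After conjugating, we may assume that $\rho(\gamma_0)=y$. Write $x:=\rho(\gamma_1)=\exp(n)$ with $n\in\g$ nilpotent. Then $x$ acts on each $R_i$ as $1+n$, and $xy$ is conjugate to $z^{-1}$. We will express the character of $R_2\circ\rho$ in terms of four numbers, and then show that the class of $xy$ determines these numbers.

On $R_2$, we have $n(v)=\ang{v}{q}p-\ang{v}{p}q$ for vectors $p$ and $q$ that span a totally isotropic plane. Define $\varphi\colon\CC^2\to R_2$ and $\varphi^*\colon R_2\to\CC^2$ by
\[
\varphi(u_1,u_2)=u_1p+u_2q,\qquad \varphi^*(v)=(\ang{v}{q},-\ang{v}{p}).
\]
Then $n=\varphi\varphi^*$ and $\varphi^*\varphi=0$. For each eigenvalue $\lambda$ of $y$ on $R_2$, let $P_\lambda$ be the projection to the $\lambda$-eigenspace, and define the $2\times2$ matrix $M_\lambda:=\varphi^*P_\lambda\varphi$. We have $\sum_\lambda M_\lambda=0$. The adjoint of $P_\lambda$ is $P_{1/\lambda}$, which gives
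\[
M_{1/\lambda}=M_\lambda-\tr(M_\lambda)I.
\]

The six distinct eigenvalues of $y$ are $\lambda_r^{\pm1}$, where $\lambda_r:=\ee(a_r)$. Write $A_r:=M_{\lambda_r}$. The matrices $A_2$ and $A_3$ have rank at most one, since $\lambda_2$ and $\lambda_3$ are simple eigenvalues. The relation $\sum_\lambda M_\lambda=0$ becomes
\begin{equation}\label{E:sum}
A_1+A_2+A_3=\tfrac12(\tr A_1+\tr A_2+\tr A_3)\,I.
\end{equation}
The trace on $R_2$ of a word in $x^{\pm1}$ and $y^{\pm1}$ is a linear combination of the trace of a power of $y$ and of terms
\[
\tr(ny^{k_1}\cdots ny^{k_d})=\tr\Big(\big({\textstyle\sum_\lambda}\lambda^{k_1}M_\lambda\big)\cdots\big({\textstyle\sum_\lambda}\lambda^{k_d}M_\lambda\big)\Big).
\]
By \eqref{E:sum}, we can eliminate $A_1$. The trace of a non-empty word in $A_2$ and $A_3$ is a monomial in $\tr A_2$, $\tr A_3$ and $\tr(A_2A_3)$. So the character of $R_2\circ\rho$ is determined by
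\[
\tr A_1,\qquad\tr A_2,\qquad\tr A_3,\qquad\tr(A_2A_3).
\]

Let $n_0$ be the component of $n$ in the Cartan subalgebra, and put $h_i:=\alpha_i(n_0)/2$. Since $\tr M_\lambda=\tr(P_\lambda n)$, we have
\[
\tr A_1=2h_2,\qquad \tr A_2=h_3-h_1,\qquad \tr A_3=h_3+h_1.
\]
Put $c_i:=\beta_i+\beta_i^{-1}$ and $X_i:=(\beta_i-\beta_i^{-1})h_i$. By \eqref{E:weights},
\[
\tr R_i(xy)-\tr R_i(y)=2X_i+c_kX_j+c_jX_k.
\]
This is a linear system for $X_1,X_2,X_3$ whose left side is known. Its determinant is $-2\kappa$, where
\[
\kappa:=c_1^2+c_2^2+c_3^2-c_1c_2c_3-4=\kappa_2\kappa_3,\qquad \kappa_r:=\lambda_r+\lambda_r^{-1}-\lambda_1-\lambda_1^{-1}.
\]
We have $\kappa\neq0$ since $0<a_1<a_2<a_3<\frac12$. So the $h_i$, and with them the numbers $\tr A_r$, do not depend on $\rho$.

Finally, \eqref{E:sum} shows that $\sum_\lambda\lambda M_\lambda=\kappa_2A_2+\kappa_3A_3+cI$, where the scalar $c$ depends only on the $\tr A_r$. On $R_2$, the known quantity
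\[
\tr((xy)^2)=\tr(y^2)+2\tr(ny^2)+\tr\big((\kappa_2A_2+\kappa_3A_3+cI)^2\big)
\]
is therefore the sum of $2\kappa\tr(A_2A_3)$ and a function of the $\tr A_r$. So $\tr(A_2A_3)$ does not depend on $\rho$ either.

\end{document}
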